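# The largest Bell violation with a given number of settings

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bipartite Bell inequality with $n$ settings per party has quantum violation $O(n)$, while the best known examples achieve about $\sqrt n$. We show that the true order is $n$, and that it is attained with polynomially many outcomes and $O(\log n)$ EPR pairs. For games with any number of players we find the exact supremum of the quantum-to-classical ratio. We also determine the critical detection efficiency in terms of the number of settings: we prove a conjecture of Massar and Pironio and show that their bounds are sharp in quantum theory. Finally, we prove that a violation of order $n$ is impossible with $n$ settings if the number of outcomes or the dimension is also $O(n)$.

## 1. Introduction

### Definitions

There are $N\ge2$ players. Player $i$ receives a question (setting) $x_i$ from a set $X_i$ of size $n_i$ and returns an answer (outcome) $a_i$ from a finite set. A *behaviour* is a conditional distribution $P(a\mid x)$. It is

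- *local* if it is a mixture of deterministic strategies $a_i=f_i(x_i)$;
- *quantum* if it arises from local POVMs on a finite-dimensional tensor product;
- *no-signalling* if the marginal of each set of players depends only on their own questions.

A *Bell functional* is a real array $M(x,a)$. We write $\omega(M)$, $\omega^*(M)$ and $\omega^{\rm ns}(M)$ for the supremum of $|\langle M,P\rangle|$ over these three classes. When $\omega(M)>0$, the *violation* is $\omega^*(M)/\omega(M)$. A *game* is a functional $\pi(x)V(x,a)$, where $\pi$ is a probability distribution and $0\le V\le1$.

In a two-player game with $V\in\{0,1\}$, the *winning graph* of a deterministic strategy is the bipartite graph of the question pairs on which it wins.

### Previous results

**Violations.** For two players with $n$ questions, $K$ answers and local dimension $d$, the violation is $O(\min\{n,K,d\})$ [DKLR, JPPVW, JP]. If one player has $m$ questions, it is at most $2m-1$ [Lo].

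The bounds in $K$ and $d$ are nearly attained. Buhrman, Regev, Scarpa and de Wolf [BRSW] obtain $\Omega(K/\log^2K)$ with $d=K$. They use exponentially many questions, a number reduced to $O(K^8)$ in [JOP].

In terms of questions, the best lower bounds I know are of order $\sqrt n$ up to logarithms. Junge and Palazuelos [JP] obtain $\Omega(\sqrt n/\log n)$ with $n=K=d$; see also [Re]. This quadratic gap is recorded in [LLNRS, Table 1]. For $2\times2$ questions, games with quantum value $1$ and classical value $3/4$ are known in the limit of many answers [ZRGW, MV].

**Detection efficiency.** Let $P^\eta$ be obtained from $P$ by independently replacing each answer, with probability $1-\eta$, by a "no click" symbol. Let $\eta^*(n_1,\dots,n_N)$ be the supremum of those $\eta$ for which $P^\eta$ is local for every quantum $P$ with these numbers of questions. Massar and Pironio [MP] proved
$$\eta^*(m,n)\ge\frac{m+n-2}{mn-1}.\tag{1}$$
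They conjectured $\eta^*(n,\dots,n)\ge N/((N-1)n+1)$ and verified this by computer for $N\le500$.

Both bounds are sharp for two settings per party [Eb, LS]. Sharpness for more settings was left open. For example, with four settings the bound (1) is $0.4$, whereas [VPB] achieves $0.618$. See [MCBPC] for asymptotic constructions. Cao and Peng [CP] proved that (1) is sharp for no-signalling behaviours. They left open the quantum case, and also the exact no-signalling threshold for $N\ge3$.

### New results

**Theorem 1 (linear violation).** For every $n\ge2$ there is a two-player game $G$, with $n$ questions and at most $4n^{278}$ answers per player, such that
$$\omega^*(G)=1,\qquad \omega(G)\le 960/n.$$
The quantum value is attained with $2\lceil200\ln n\rceil$ EPR pairs.

**Theorem 2 (exact constant).** Over all games with $n_1,\dots,n_N$ questions,
$$\sup_G\frac{\omega^*(G)}{\omega(G)}=\sup_G\frac{\omega^{\rm ns}(G)}{\omega(G)}=R:=\frac{n_1n_2\cdots n_N}{1+\sum_i(n_i-1)}.$$
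Over all bipartite Bell functionals with $m\le n$ questions,
$$\frac{2mn}{m+n-1}-1\le\sup_M\frac{\omega^*(M)}{\omega(M)}\le2m-1.$$
In particular, $2m-1$ is the best possible bound depending only on $m$.

**Theorem 3 (detection efficiency).** For all $m,n,N\ge2$,
$$\eta^*(m,n)=\frac{m+n-2}{mn-1},\qquad \eta^*(\underbrace{n,\dots,n}_{N})=\frac{N}{(N-1)n+1}.$$
The thresholds for no-signalling behaviours are the same.

**Theorem 4 (no simultaneous optimality).** Let $P$ be a bipartite quantum behaviour of local dimension $d$ in which Alice has $m$ questions and each player has at most $K$ answers. Put $\kappa=\min\{K,d\}$. Then:

(a) $\langle G,P\rangle\le5(m\kappa)^{1/3}\,\omega(G)$ for every game $G$;

(b) $|\langle M,P\rangle|\le54\,m^{1/3}\kappa^{1/2}\,\omega(M)$ for every Bell functional $M$.

In the regime $n=K=d$ of [JP], this improves the upper bound from $O(n)$ to $O(n^{5/6})$, and to $O(n^{2/3})$ for games. It also shows that a game as in Theorem 1 needs $\Omega(n^2)$ answers and dimension $\Omega(n^2)$.

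### Related ideas

Junge's paper [Ju] studies what changes when the injective norm on $\ell_1\otimes E$ is replaced by the minimal operator space norm. Section 2 of that paper separates bounded from completely bounded maps by a random configuration of matrices. An algebraic identity, valid for every configuration, keeps the matrix-level pairing large. Randomness makes the Banach space norm small, already in matrices of polynomial size. Clifford generators provide its deterministic examples.

Theorem 1 shows a similar pattern in $\ell_1^n(\ell_\infty^K)\otimes\ell_1^n(\ell_\infty^K)$, where a game satisfies $\|G\|_\varepsilon=\omega(G)$ and $\|G\|_{\min}\ge\omega^*(G)$ [PV]. The Clifford relations supply the identity, and a random placement of the generators makes the injective norm small. We use a counting argument where Junge uses Chevet's inequality.

The basic block is the Mermin–Peres square [Me, Pe]. Its parallel repetition was known to give violations $n^c$ for a small $c>0$ [JPPVW]. Subsampling the questions of a game appears in [AIM]. Theorems 2 and 3 sharpen the mechanism of Theorem 1, which is to force every winning graph to be sparse. They use Hardy's ladder [BBDH], repeated in parallel as Mančinska and Vidick [MV] did for two settings.

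## 2. Random Clifford configurations: proof of Theorem 1

### The block

Let $\gamma_s,\gamma'_s$ ($s=1,2,3$) be six anticommuting self-adjoint unitaries on $\mathbb C^8$. Put $E_{st}=i\gamma_s\gamma'_t$ and $\Gamma=E_{11}E_{22}E_{33}$.

For $\sigma\in S_3$, the three self-adjoint unitaries $E_{s\sigma(s)}$ commute and have product $\operatorname{sgn}(\sigma)\Gamma$. The operator $\Gamma$ commutes with every $E_{st}$ and anticommutes with $\gamma_1$. We restrict to its $+1$ eigenspace, which has dimension $4$.

In the block, Alice's *label* is an even permutation $\sigma$ and Bob's is an odd permutation $\tau$. Each player answers with a vector in $\{\pm1\}^3$ whose product is the sign of that player's label. They win if the two vectors agree at the unique $s$ with $\sigma(s)=\tau(s)$. We need two facts.

**(B1)** *Two EPR pairs win with certainty.* On the maximally entangled state in $\mathbb C^4\otimes\mathbb C^4$, Alice measures the $E_{s\sigma(s)}$ and Bob measures the transposes of the $E_{s\tau(s)}$.

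**(B2)** *Given answers for all three labels of one player, some label of the other player has no answer that wins against all three.* The graphs of the even permutations partition $\{1,2,3\}^2$, and so do those of the odd permutations. If (B2) failed, there would be nine signs whose product is both $+1$ and $-1$.

### The game

Let $r=\lceil200\ln n\rceil$. Give each of the $2n$ questions a list of $r$ labels of the appropriate parity, all uniform and independent. These lists are fixed as part of the game.

The referee picks a uniform pair of questions. The players must win all $r$ blocks specified by their lists. There are $4^r\le4n^{278}$ answers per question. By (B1), $2r$ EPR pairs win with certainty for every choice of the lists.

**Lemma 5.** The lists can be chosen so that every winning graph has the following property. For each set $S$ of questions of one player, at most $60|S|$ questions of the other player have three or more neighbours in $S$.

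*Proof.* By symmetry it suffices to show that the property fails for sets of Alice's questions with probability less than $1/2$.

Three distinct questions of Alice have three different labels in a given block with probability $2/9$. By Chernoff's bound, the probability that this happens in fewer than $r/9$ blocks is at most $e^{-r/36}$. So, except with probability $n^3e^{-r/36}\le n^{-2}$, every triple has at least $r/9$ such blocks. Fix lists for Alice with this property.

Fix a set $S$ of size $s\ge1$ and an assignment $\alpha$ of answers to $S$. Say that a question $y$ of Bob is *captured* if some answer to $y$ wins against at least three members of $S$. This event depends only on the list of $y$, so these events are independent for different $y$. By (B2) and a union bound over triples, each has probability at most
$$n^3(2/3)^{r/9}\le n^3e^{-0.045r}.$$
Since $n\le e^{0.005r}$, the probability that some pair $(S,\alpha)$ with $|S|=s$ captures at least $60s$ questions is at most
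$$n^s4^{rs}\bigl(n^4e^{-0.045r}\bigr)^{60s}\le e^{1.4rs-1.5rs}\le n^{-20s}.$$
Finally, $n^{-2}+\sum_{s\ge1}n^{-20s}<1/2$. ∎

Fix such lists and let $W$ be a winning graph. Suppose that $W$ has a nonempty subgraph of minimum degree at least $480$. Call its two sides $U$ and $V$, with $|U|\le|V|$.

Form $S\subseteq U$ by keeping each vertex independently with probability $1/120$. The number of neighbours in $S$ of any $v\in V$ dominates a binomial variable with mean $4$ and variance less than $4$. By Cantelli's inequality, it is at least $3$ with probability greater than $1/2$. The expected number of vertices with three or more neighbours in $S$ therefore exceeds
$$|V|/2\ge|U|/2=60\,\mathbb E|S|.$$
This contradicts Lemma 5.

So we can delete the $2n$ vertices of $W$ one at a time, each having degree less than $480$ when deleted. Hence $W$ has at most $960n$ edges, and $\omega(G)\le960/n$. ∎

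## 3. The exact constant: proof of Theorem 2

If the number of answers is unrestricted, we can exclude every cycle from the winning graphs.

**Lemma 6.** Let $X,Y$ be finite question sets and let $\varepsilon>0$. There is a winning condition, with finite answer sets, such that:

1. every winning graph is a forest;
2. some quantum strategy wins on each question pair with probability at least $1-\varepsilon$.

*Proof.* First fix a cycle $C=(z_0,\dots,z_{2k-1})$, $k\ge2$, in the complete bipartite graph on $X\sqcup Y$, and an integer $r$. In the *test for $C$*, each player answers with a subset of $\{1,\dots,r\}$. Write $S_j$ for the answer to $z_j$. The conditions are:

- on the edge $z_jz_{j+1}$, for $0\le j\le2k-2$, we require $S_j\subseteq S_{j+1}$;
- on the edge $z_{2k-1}z_0$, we require $S_0\not\subseteq S_{2k-1}$;
- on every other question pair, the test is passed automatically.

No deterministic strategy passes this test on all edges of $C$.

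For the quantum strategy, put
$$\psi=\frac{e_0\otimes e_0+2e_1\otimes e_1}{\sqrt5},\qquad w_j=e_0+2^je_1.$$
The players share $r$ copies of $\psi$. On question $z_j$, a player measures the projection onto $\mathbb Cw_j$ in each copy and returns the set of copies with outcome $1$. On a question outside $C$, the player returns $\emptyset$.

If either player obtains outcome $1$ for $w_j$, the partner's qubit becomes proportional to $w_{j+1}$. So all the required inclusions hold with certainty.

Now consider one copy on the closing edge. The player asked $z_0$ obtains $1$ with probability $1/2$, leaving the partner with $w_1$. The partner then obtains $0$ with probability
$$\sin^2\angle(w_1,w_{2k-1})\ge\sin^2\angle(w_1,w_3)=\frac{36}{325}>\frac1{10}.$$
The test therefore fails with probability at most $(19/20)^r$.

Finally, require the players to pass the tests for all cycles at once, with a separate answer component and separate copies of $\psi$ for each cycle. This gives property 1. Property 2 follows for large $r$ by a union bound over the cycles. ∎

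**Lemma 7.** Let $H$ be an $N$-partite graph with nonempty parts and $v$ vertices, in which every two parts induce a forest. Then $H$ has at most $v-N+1$ cliques of size $N$.

*Proof.* We use induction on $N$, the case $N=1$ being trivial. Let $T$ be the number of cliques. We may assume that $T>0$ and, after deleting vertices, that every vertex lies in a clique.

The induction hypothesis, applied to the neighbourhood of a vertex $z$, shows that $z$ lies in at most $\deg z-(N-2)$ cliques. Summing the forest bound over pairs of parts shows that $H$ has at most $(N-1)v-\binom N2$ edges. Therefore
$$NT\le2(N-1)v-N(N-1)-(N-2)v=N(v-N+1).\qquad∎$$

**Lower bound for games.** Choose the questions uniformly. Require every pair of players to win its own instance of Lemma 6. The quantum value is at least $1-\binom N2\varepsilon$.

The question tuples won by a deterministic strategy are exactly the $N$-cliques in the union of its pairwise winning graphs. By Lemma 7 there are at most $1+\sum_i(n_i-1)$ of them. Thus $\omega\le1/R$. Now let $\varepsilon\to0$.

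**Upper bound for games.** Let $P$ be no-signalling. Using shared randomness, choose a uniform question tuple $z$ and sample $c\sim P(\cdot\mid z)$. On question $z_i$, player $i$ answers $c_i$. On a question $x_i\ne z_i$, the player samples from $P(\cdot\mid x_i,z_{-i})$ conditioned on the other answers being $c_{-i}$.

By no-signalling, the answers have law $P(\cdot\mid x)$ whenever $x$ and $z$ differ in at most one coordinate. For each $x$, this event has probability $1/R$. The resulting local behaviour therefore dominates $P/R$ entrywise, and $\omega^{\rm ns}(G)\le R\,\omega(G)$.

**Bipartite Bell functionals.** Subtract $1/(2R)$ from the payoff of the game constructed above. Its local values then lie in $[-1/(2R),1/(2R)]$, so its violation is at least $2R(1-\varepsilon)-1$.

For completeness we prove the known upper bound. Choose a uniform question $z$ of Alice and sample her answer $c$ to it. Bob answers according to $P$ conditioned on $(z,c)$. Alice answers $c$ if asked $z$, and otherwise samples independently from her marginal. This gives the local behaviour
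$$L=\tfrac1mP+\bigl(1-\tfrac1m\bigr)P_A\otimes P_B.$$
Hence $P=mL-(m-1)P_A\otimes P_B$, and $|\langle M,P\rangle|\le(2m-1)\,\omega(M)$. ∎

## 4. Detection efficiency: proof of Theorem 3

If $P^\eta$ is local, then so is $P^{\eta'}$ for $\eta'<\eta$, since the players can discard answers. It therefore suffices to give local models at the stated thresholds and nonlocal quantum examples above them.

### Local models

For two players we use [MP, Theorem 1]: $P^\eta$ is local at $\eta=(m+n-2)/(mn-1)$. As noted in [CP], this holds for every no-signalling $P$.

For $N$ players, let $\eta=N/((N-1)n+1)$. We use the protocols of [MP]. The missing step there was to show that the mixing weights are nonnegative, and we do this by writing them in closed form. Put $p_0=(1-\eta)^N$ and define $p_1,\dots,p_N$ by
$$g(z)=\sum_{j=1}^Np_jz^{j-1}=\eta\sum_{i=0}^{N-1}(1-\eta)^{N-1-i}\bigl(1+n\eta(z-1)\bigr)^i.$$
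Setting $z=1$ gives $\sum_{j\ge0}p_j=1$.

Since $1-n\eta=-(1-\eta)/(N-1)$, we have
$$g(z)=\eta(1-\eta)^{N-1}\sum_{i=0}^{N-1}\Bigl(w-\frac1{N-1}\Bigr)^i,\qquad w=\frac{n\eta z}{1-\eta}.$$
The coefficient of $w^k$ in the last sum is
$$\sum_{i=k}^{N-1}\binom ik\Bigl(\frac{-1}{N-1}\Bigr)^{i-k}.$$
This alternating sum begins with $1$. For $k\le i\le N-2$, the ratio of the absolute values of terms $i+1$ and $i$ is
$$\frac{i+1}{(i+1-k)(N-1)}\le1.$$
Hence every $p_j$ is nonnegative.

Let $P$ be no-signalling. The shared randomness consists of:

- a number $j$ with law $(p_j)$ and a uniform set $T$ of $j$ players;
- if $j\ge1$, a uniform leader in $T$;
- an independent uniform guessed question for each other member of $T$;
- answers to these guesses, sampled from the corresponding marginal of $P$.

Players outside $T$ never click. A non-leader in $T$ clicks only if the guess is correct, and then gives the sampled answer. The leader always clicks, and answers according to $P$ conditioned on the guesses and sampled answers.

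By no-signalling, given the set of players who click, their answers follow the correct marginal of $P$. The law of this set is invariant under permutations of the players. Its size has generating function
$$p_0+\zeta\,g\Bigl(1+\frac{\zeta-1}n\Bigr)=(1-\eta)^N+\eta\zeta\sum_{i=0}^{N-1}(1-\eta)^{N-1-i}(1-\eta+\eta\zeta)^i=(1-\eta+\eta\zeta)^N.$$
So the clicks are independent, each with probability $\eta$, and the model produces $P^\eta$.

### Quantum examples

Let $P$ be the quantum behaviour of Section 3, in which every pair of players plays Lemma 6 with error $\varepsilon$. Suppose that $P^\eta$ is a mixture of deterministic strategies. For such a strategy, let $s_i$ be the number of questions on which player $i$ clicks. For every set $I$ of players,
$$\mathbb E\prod_{i\in I}s_i=\prod_{i\in I}(n_i\eta).\tag{2}$$

Call a strategy *bad* if, on some pair of questions, two players both click and lose their game. By a union bound, bad strategies have total weight $O(\varepsilon)$. Here and below the implied constants depend only on $N$ and the $n_i$.

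A strategy that is not bad has $s_i\ge2$ for at most one $i$. Otherwise some winning graph would contain a 4-cycle.

*Two players.* A strategy that is not bad satisfies $(s_1-1)(s_2-1)\le\mathbf 1\{s_1=s_2=0\}$. Also $\Pr(s_1=s_2=0)\le(1-\eta)^2$. By (2),
$$(m\eta-1)(n\eta-1)\le(1-\eta)^2+O(\varepsilon),$$
that is, $(mn-1)\eta^2-(m+n-2)\eta\le O(\varepsilon)$. For $\eta$ above the stated threshold, this is false when $\varepsilon$ is small.

*$N$ players.* A strategy that is not bad satisfies
$$\bigl((N-1)n+1\bigr)\prod_is_i\le n\sum_i\prod_{j\ne i}s_j.$$
This is clear if some $s_i=0$. Otherwise $(s_i)$ is a permutation of $(s,1,\dots,1)$, and the inequality reduces to $s\le n$. By (2),
$$\bigl((N-1)n+1\bigr)\eta^N\le N\eta^{N-1}+O(\varepsilon).$$
Again this is false above the threshold when $\varepsilon$ is small. ∎

## 5. No simultaneous optimality: proof of Theorem 4

By convexity we may assume that the state is pure. Let $D$ be the diagonal matrix of its Schmidt coefficients, and let $A_{xa},B_{yb}$ be the POVM elements in the Schmidt bases. In the real Hilbert space of Hermitian matrices with the trace inner product, put
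$$u_{xa}=D^{1/2}A_{xa}D^{1/2},\qquad v_{yb}=D^{1/2}B_{yb}^{T}D^{1/2}.$$
Then $P(a,b\mid x,y)=\langle u_{xa},v_{yb}\rangle$ and $\sum_au_{xa}=\sum_bv_{yb}=D$. All inner products among these vectors are nonnegative. The marginals are $p_{xa}=\langle u_{xa},D\rangle$ and $q_{yb}=\langle v_{yb},D\rangle$. Outcomes of marginal probability zero have zero vectors and are omitted from the sums below.

We record three facts. First, $\|u_{xa}\|^2\le\|A_{xa}\|\,p_{xa}$ and $\sum_a\|A_{xa}\|\le\kappa$, and likewise for Bob. With Cauchy–Schwarz this gives
$$\sum_b\frac{\|v_{yb}\|^2}{q_{yb}}\le\kappa,\qquad\sum_a\|u_{xa}\|\le\sqrt\kappa.\tag{3}$$

Second, the Gram matrix of $(v_{yb}/\sqrt{q_{yb}})_b$ has nonnegative entries and fixes the positive vector $(\sqrt{q_{yb}})_b$. Its norm is therefore $1$. So for every $w$,
$$\sum_b|\langle w,v_{yb}\rangle|\le\Bigl(\sum_b\frac{\langle w,v_{yb}\rangle^2}{q_{yb}}\Bigr)^{1/2}\le\|w\|.\tag{4}$$

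Third, each pair $(x',a')$ defines a randomized strategy for Alice:
$$\alpha_{x'a'}(a\mid x)=\langle u_{xa},u_{x'a'}\rangle/p_{x'a'}.$$

### Part (a)

Rescale so that $\omega(G)=1$, and let $L=(m\kappa)^{1/3}\ge1$. Put
$$r_y(x,a)=\sum_bG(xa,yb)\,q_{yb},\qquad\mu_y=\sum_{x,a}p_{xa}\,r_y(x,a).$$
Independent sampling from the marginals is a local strategy, so $\sum_y\mu_y\le1$. Questions with $\mu_y=0$ contribute nothing and are omitted.

Call $(x,a,y)$ *heavy* if $r_y(x,a)>\mu_y/L$. For each $y$, the heavy pairs $(x,a)$ have total $p$-mass at most $L$.

*Heavy triples.* Consider the following local strategy. Sample answers $a_x\sim p_{x\cdot}$ independently, and mark each $x$ independently with probability $1/(2L)$. Alice answers $a_x$. If exactly one marked $x$ makes $(x,a_x,y)$ heavy, Bob answers $y$ according to $P$ conditioned on $(x,a_x)$. Otherwise he answers arbitrarily.

For a given heavy triple $(x,a,y)$, the probability that another marked question is also heavy for $y$ is at most $1/2$. So this strategy dominates $P/(4L)$ on heavy triples. They therefore contribute at most $4L$ to $\langle G,P\rangle$.

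*Other triples.* Let $G'$ be $G$ with its heavy entries set to zero, and put $w_{yb}=\sum_{x,a}G'(xa,yb)\,u_{xa}$. The numbers
$$\beta_{x'a'}(b\mid y)=L\,G'(x'a',yb)\,q_{yb}/\mu_y$$
are nonnegative and have sum at most $1$ over $b$. Since $0\le G'\le G$,
$$\sum_{y,b}\frac{q_{yb}}{\mu_y}\|w_{yb}\|^2=\frac1L\sum_{x',a'}p_{x'a'}\,\langle G',\alpha_{x'a'}\otimes\beta_{x'a'}\rangle\le\frac mL.$$
By Cauchy–Schwarz and (3),
$$\langle G',P\rangle=\sum_{y,b}\langle w_{yb},v_{yb}\rangle\le\sqrt{m\kappa/L}=L.$$
The total is at most $5L$. ∎

### Part (b)

Let $\|M\|_\varepsilon$ be the supremum of $|\langle M,f\otimes g\rangle|$ over real arrays with $\sum_a|f(x,a)|\le1$ for all $x$ and $\sum_b|g(y,b)|\le1$ for all $y$.

**Reduction to the injective norm.** Fix $x_0,a_0$. For $f$ as above put $c_x=\sum_af(x,a)$ and
$$(Jf)(x,a)=f(x,a)+\mathbf 1\{a=a_0\}(c_{x_0}-c_x).$$
Every row of $Jf$ has sum $c=c_{x_0}$ and $\ell_1$-norm at most $3$. Hence $Jf=\frac{3+c}2f_+-\frac{3-c}2f_-$ for some randomized strategies $f_\pm$.

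Define $J'$ in the same way for Bob. Then $\|M\circ(J\otimes J')\|_\varepsilon\le9\,\omega(M)$, and $(J\otimes J')P=P$ by no-signalling. It therefore suffices to prove that $|\langle M,P\rangle|\le6m^{1/3}\sqrt\kappa$ whenever $\|M\|_\varepsilon\le1$.

We use the following elementary inequality of Rosenthal type.

**Lemma 8.** Let $\xi_x\ge0$ be finitely many independent bounded random variables, and let $s=\mathbb E(\sum_x\xi_x^2)^{1/2}$. If random variables $h_x$ satisfy $0\le h_x\le A$ and $\sum_x\mathbb Eh_x^2\le B^2$, then $\sum_x\mathbb E\,\xi_xh_x\le(A+B)s$.

*Proof.* Assume $s>0$ and read $0/0$ as $0$. Put $Z=(\sum_x\xi_x^2)^{1/2}$, and let $Z_x$ be the same expression without the term $x$. Then $Z\le\xi_x+Z_x$, the variable $Z_x$ is independent of $\xi_x$, and $\mathbb EZ_x\le s$. Jensen's inequality gives
$$s=\sum_x\mathbb E\frac{\xi_x^2}Z\ge\sum_x\mathbb E\frac{\xi_x^2}{\xi_x+s}.$$
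In particular, $\sum_x\mathbb E(\xi_x/(\xi_x+s))^2\le1$. Now write
$$\xi_x=\frac{\xi_x^2}{\xi_x+s}+s\,\frac{\xi_x}{\xi_x+s}.$$
The first part contributes at most $As$. By Cauchy–Schwarz, the second contributes at most $Bs$. ∎

**Splitting $P$.** Let $\lambda=m^{-1/3}$, and define positive operators by
$$Sw=\frac1m\sum_{x,a}\frac{\langle u_{xa},w\rangle}{p_{xa}}\,u_{xa},\qquad T=(S+\lambda)^{-1}.$$
Then $P=F_1+F_2$, where
$$F_1(xa,yb)=\langle u_{xa},STv_{yb}\rangle,\qquad F_2(xa,yb)=\lambda\langle u_{xa},Tv_{yb}\rangle.$$

**The first term.** We have
$$F_1(xa,yb)=\frac1m\sum_{x',a'}\alpha_{x'a'}(a\mid x)\,\langle Tu_{x'a'},v_{yb}\rangle.$$
By (3), (4) and $\|T\|\le1/\lambda$, it follows that $|\langle M,F_1\rangle|\le\sqrt\kappa/\lambda$.

**The second term.** Sample answers $a_x$ independently from the distributions
$$\rho_{xa}=\frac12\Bigl(p_{xa}+\frac{\|u_{xa}\|}{\sum_{a'}\|u_{xa'}\|}\Bigr).$$
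Define
$$\xi_y(x,a)=\Bigl(\sum_bq_{yb}M(xa,yb)^2\Bigr)^{1/2},\qquad h_y(x,a)=\frac1{\rho_{xa}}\Bigl(\sum_b\frac{F_2(xa,yb)^2}{q_{yb}}\Bigr)^{1/2}.$$
By Cauchy–Schwarz in $b$,
$$|\langle M,F_2\rangle|\le\sum_y\sum_x\mathbb E\,\xi_y(x,a_x)\,h_y(x,a_x).$$

From (3), (4) and $\|\lambda T\|\le1$ we get $h_y\le2\sqrt\kappa$. Since $\rho\ge p/2$ and $\|\lambda^2TST\|\le\lambda/4$, we also have
$$\sum_{x,a}\rho_{xa}h_y(x,a)^2\le2m\sum_b\frac{\langle v_{yb},\lambda^2TSTv_{yb}\rangle}{q_{yb}}\le\frac{m\lambda\kappa}2.$$

Let $s_y=\mathbb E(\sum_x\xi_y(x,a_x)^2)^{1/2}$, and let $\epsilon_x$ be independent uniform signs. Khintchine's inequality in the Hilbert space $L_2(q_{y\cdot})$, with the constant $\sqrt3$ obtained from fourth moments, gives
$$\sum_ys_y\le\sqrt3\;\mathbb E\sum_y\max_b\Bigl|\sum_x\epsilon_xM(xa_x,yb)\Bigr|\le\sqrt3\,\|M\|_\varepsilon\le\sqrt3.$$
Applying Lemma 8 for each $y$ and adding the first term, we obtain
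$$|\langle M,P\rangle|\le\frac{\sqrt\kappa}\lambda+\sqrt3\Bigl(2\sqrt\kappa+\sqrt{m\lambda\kappa/2}\Bigr)\le6\,m^{1/3}\sqrt\kappa.\qquad∎$$

## 6. What remains open

The constants in Theorem 1 are not optimized. The least number of answers for a game with $n$ questions and violation $\Omega(n)$ lies between the orders $n^2$ and $n^{278}$. When $n=K=d$, the exponent of the largest violation lies between $1/2$ and $5/6$. For signed functionals with equally many questions on both sides, Theorem 2 determines the supremum only up to a factor of $2$. The examples approaching the thresholds of Theorem 3 use very many outcomes, and I do not determine the thresholds for a fixed number of outcomes.
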